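\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\tO}{\widetilde{\Omega}}
\allowdisplaybreaks

\title{Null controllability of heat-heat cascades with a nonlinear coupling away from the control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper deals with a cascade of two heat equations on a bounded domain of any dimension. The control acts on the first component $z$, on an arbitrary open subset of the domain or of its boundary. The second component is driven by a term $q(x)f(z)$ whose support need not meet the control region. When $f$ is linear, controllability can be destroyed by resonances or require a minimal time, and the known multidimensional results rest on geometric conditions.
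\\
We prove that these restrictions disappear when the first nonlinear term of $f$ has odd degree, as for $z^3$, $\sin z$ or $\tanh z$. The cascade is then locally null controllable in any time, for every Lipschitz coupling region, every control region, and all diffusion and reaction coefficients. For odd nonlinear polynomials, in particular for $z+\varepsilon z^3$ with any $\varepsilon\neq0$, null controllability is global. The condition on the degree is sharp, and so is the H\"older exponent of the cost, up to the endpoint. The key idea is to send a train of short oscillating pulses, which switch the coupling on and off from a distance while having almost no effect of their own. Finally, we extend the results to cascades coupled in the boundary conditions.
\end{abstract}

\section{Introduction}

In a cascade of heat equations, the control reaches the second equation only through the first one, and this may fail for spectral reasons. Lhachemi, Prieur and Tr\'elat \cite{LPT} studied the case $f(z)=sz$ of the system
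\begin{subequations}\label{eq:LPT}
\begin{align}
&\partial_t y=\partial_{xx}y+ay, && \partial_x y(t,0)=f(z(t,0)), && y(t,1)=0,\\
&\partial_t z=\partial_{xx}z+bz, && \partial_x z(t,0)=u(t), && \partial_x z(t,1)=0 .
\end{align}
\end{subequations}
They determined the resonant pairs $(a,b)$ at which modes are lost (when $a=b$, all the modes of $y$), designed stabilizing feedbacks away from these resonances, and left cascades in higher dimension for future work.

Here $\Omega\subset\R^d$, $d\geq1$, is a bounded connected open set with smooth boundary, and our main object is the cascade
\begin{subequations}\label{eq:sys}
\begin{align}
&\partial_t y=\nu\Delta y+ay+q(x)f(z), && y|_{\partial\Omega}=0, \label{eq:y}\\
&\partial_t z=\Delta z+bz+1_\omega u, && z|_{\partial\Omega}=0, \label{eq:z}
\end{align}
\end{subequations}
where $\nu>0$, $a,b\in\R$, $q\in L^\infty(\Omega)$, $f:\R\to\R$ is continuous, and $\omega\subset\Omega$ is open and nonempty. We also consider boundary control on a nonempty open set $\gamma\subset\partial\Omega$, for which \eqref{eq:z} is replaced by
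\begin{equation}\label{eq:zb}
\partial_t z=\Delta z+bz,\qquad z|_{\partial\Omega}=1_\gamma u .
\end{equation}

For linear $f$, system \eqref{eq:sys} is null controllable if $q$ is bounded below by a positive constant on an open part of $\omega$ \cite{GBdT}. Disjoint control and coupling regions and boundary control are two long-standing problems of the subject; see the survey \cite{survey}. For disjoint regions, a unique continuation principle was obtained in \cite{KdT}. Null controllability was proved for nonnegative couplings and equal operators, in dimension one \cite{RdT} or under the geometric control condition for waves \cite{Alabau,AL}. If $q$ changes sign, approximate controllability can fail \cite{BO} and a positive minimal time can appear \cite{AKBGBdT,LPT2}, already for $d=1$. Boundary control is subject to resonances \cite{FCGBdT}, and its one-dimensional theory has been carried over to cylinders \cite{BBGBO}.

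Nonlinear couplings were considered by Coron, Guerrero and Rosier \cite{CGR}, who proved local null controllability for $f(z)=z^3$ and $q\equiv1$. Le Balc'h \cite{LeBalch} treated all couplings that behave like an odd power, and longer cascades are studied in \cite{CG,LBT}. These works are the closest to ours. In all of them the coupling is active inside $\omega$, where $z$ can be prescribed at will. This freedom is lost when $q$ vanishes on $\omega$, because $z$ then solves the free heat equation on the coupling region.

We show that a nonlinear term of odd degree nevertheless removes the obstructions listed above. An informal version of our result follows; the complete statements are Theorems~\ref{thm:local}, \ref{thm:global} and~\ref{thm:bc}.

\begin{theorem}
Let $q=1_O$, where $O\subset\Omega$ is any nonempty Lipschitz open set. Assume that $f(0)=0$ and that the first nonlinear term in the Taylor expansion of $f$ has odd degree. Then, for every $\omega$ (or $\gamma$), all $\nu,a,b$ and every $T>0$, the cascade is locally null controllable in time $T$. If $f$ is an odd polynomial of degree at least three, it is globally null controllable in time $T$. The same holds for \eqref{eq:LPT}, for all $a$ and $b$.
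\end{theorem}

To our knowledge, this is the first null controllability theorem for heat cascades on general multidimensional domains in which the position of the two regions is unrestricted. It does not settle the linear problem with $\nu=1$ and $a=b$. With arbitrary coefficients, however, the statement is false when $f$ is linear, and it fails for small controls when the first nonlinear term has even degree (Theorem~\ref{thm:sharp}).

The proof combines Coron's return method \cite{Coron} with the iteration of Lebeau and Robbiano \cite{LR}. What is new is the reference trajectory and the analysis of the linearized system. The trajectory $\bar z$ is a train of short, rapidly oscillating pulses. If $m$ is odd, then $\bar z$ and $\bar z^m$ are almost invisible to the low modes of $y$, whereas $m\bar z^{m-1}$ is a nonnegative coupling concentrated on short time intervals. On such an interval, a time-reversed adjoint state is an admissible variation of $z$, and its pairing with the adjoint state is close to a square. This yields a lower bound with no use of the spectrum of the coupled operator.

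Section~\ref{sec:setting} gives the assumptions and some preliminary estimates. A single pulse is built in Section~\ref{sec:pulse}, and the low modes are controlled in Section~\ref{sec:modes}. Null controllability and its optimality are proved in Section~\ref{sec:null}. Section~\ref{sec:bc} adapts the argument to boundary couplings, and Section~\ref{sec:conclusion} lists some remaining questions.

\section{Setting and spectral estimates}\label{sec:setting}

\subsection{Assumptions}

We treat the two kinds of control together. For \eqref{eq:z} we set $\tO=\Omega$. For \eqref{eq:zb} we fix a smooth bounded connected open set $\tO\supset\Omega$ such that $\partial\Omega\cap\tO\subset\gamma$ and $\omega:=\tO\setminus\overline\Omega$ is nonempty. A solution of \eqref{eq:z} on $\tO$ then restricts to a solution of \eqref{eq:zb} on $\Omega$. We extend $q$ by zero and denote its essential support by $K$.

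The coupling is only constrained near one point that can be reached from $\omega$.

\begin{assumption}\label{ass}
There exist $x_0\in\tO$ and $N\geq1$ such that:
\begin{enumerate}
\item either $x_0\in\omega$, or $x_0$ lies on the boundary of an open ball contained in a connected component $U$ of $\tO\setminus K$ that meets $\omega$;
\item $q$ does not change sign in an open neighborhood $\mathcal V$ of $x_0$;
\item for all small $\delta>0$, the set $B(x_0,\delta)\cap\Omega$ contains a ball of radius $\delta^N$ on which $|q|\geq\exp(-\delta^{-N})$ almost everywhere.
\end{enumerate}
\end{assumption}

Replacing $(y,q)$ by $(-y,-q)$ if necessary, we assume that $q\geq0$ on $\mathcal V$.

\begin{example}\label{ex}
Let $O\subset\Omega$ be a nonempty Lipschitz open set, possibly $\Omega$ itself. Let $q$ vanish outside $O$ and satisfy $q\geq c\,\mathrm{dist}(\cdot,\partial O)^k$ in $O$, with $c>0$ and $k\geq0$. Then Assumption~\ref{ass} holds for every $\omega$ and every $\gamma$. Indeed, items 2 and 3 hold at each point of $K=\overline O$ with $N=2$, by the cone property. If $\omega$ meets $O$, take $x_0\in\omega\cap O$. Otherwise, let $U$ be a component of $\tO\setminus K$ that meets $\omega$. Since $\tO$ is connected, $\partial U$ contains a point of $K\cap\tO$. Take $p\in U$ close to this point, and let $x_0$ be a point of $K$ nearest to $p$.
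\end{example}

The assumption also allows $q$ to change sign away from $x_0$, or to be a standard smooth bump function.

\subsection{Trajectories of the first equation}

Controls are bounded and initial data $(y_0,z_0)$ belong to $L^2(\Omega)\times L^\infty(\Omega)$. By the maximum principle $z$ is bounded, hence $y\in C([0,T];L^2(\Omega))$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. For a trajectory $z$ with control $u$, we set
\[
\|z\|_*=\max(\|z\|_{L^\infty},\|u\|_{L^\infty}).
\]
We denote by $\Z(t_1,t_2)$ the vector space of real trajectories that vanish, together with their control, outside $[t_1,t_2]$.

For $T\in(0,1]$ and $z_0\in L^\infty(\Omega)$, there is a trajectory such that
\begin{equation}\label{eq:NC}
z(0)=z_0,\qquad z(T)=0,\qquad \|z\|_*\leq e^{C/T}\|z_0\|_{L^\infty}.
\end{equation}
This is \cite[Theorem 3.1]{FCZ}, applied on $\tO$, together with the maximum principle.

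We also use the propagation of smallness for analytic functions \cite{Vessella}. Let $\mathcal U\subset\mathbb C^d$ be open and connected, let $B\subset\mathcal U\cap\R^d$ be a ball, and let $\mathcal K\subset\mathcal U$ be compact. There exist $C>0$ and $\theta_0\in(0,1)$ such that every bounded holomorphic function $\Phi$ on $\mathcal U$ satisfies
\begin{equation}\label{eq:AP}
\sup_{\mathcal K}|\Phi|\leq C\|\Phi\|_{L^1(B)}^{\theta_0}\|\Phi\|_{L^\infty(\mathcal U)}^{1-\theta_0}.
\end{equation}

\subsection{Low modes and scales}

Let $(e_j)$ be a real orthonormal basis of Dirichlet eigenfunctions on $\Omega$, with $-\Delta e_j=\lambda_je_j$. For $\Lambda\geq2$, let $E_\Lambda$ be the real span of $\{e_j\mid\lambda_j\leq\Lambda\}$, let $E_\Lambda^{\mathbb C}$ be the complex span, and let $\Pi_\Lambda$ be the orthogonal projector onto $E_\Lambda$. By Weyl's law and the Sobolev embedding, $\dim E_\Lambda\leq\Lambda^C$ and $\|w\|_{L^\infty}\leq\Lambda^C\|w\|$ on $E_\Lambda^{\mathbb C}$.

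We need the Lebeau--Robbiano spectral inequality with a rough dependence on the size of the observation ball. A proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:ball}
There exist $A,C\geq1$ such that, for every ball $B\subset\Omega$ of radius $\delta\leq1$,
\[
\|w\|\leq\exp\big(C\sqrt\Lambda\,\delta^{-A}\big)\|w\|_{L^2(B)}\qquad\forall\Lambda\geq2,\ \forall w\in E_\Lambda^{\mathbb C}.
\]
\end{lemma}

We fix an odd integer $m\geq3$ and set $\alpha=1/(25NA)$. All the scales of the construction are powers of one large parameter $R$:
\[
\Lambda=R^{1+\alpha},\quad L=R^{1+\alpha/2},\quad D=R^{1-6\alpha},\quad
\tau=R^{-\alpha},\quad r=R^{-4\alpha},\quad h=R^{\alpha-1}.
\]
Here $\Lambda$ is the spectral cutoff, $h$ is the duration of a pulse, and $\tau$ is the duration of the train. Writing $\ll$ when a ratio tends to zero like a power of $R$, we have
\begin{subequations}\label{eq:scales}
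\begin{align}
&\Lambda\tau=R,\qquad R^2h=\Lambda,\qquad \Lambda r^2/\tau=D,\qquad h\ll\Lambda^{-1/2}\ll r\ll\tau,\\
&\Lambda h\ll\sqrt\Lambda\ll D\ll r/h\ll1/h\ll R\ll L\ll\Lambda,\\
&\sqrt\Lambda\,(R/D)^{NA}\leq R^{19/25}\leq D. \label{eq:scales3}
\end{align}
\end{subequations}
From now on $R$ is assumed to be large enough, and $c,C$ denote positive constants independent of $R$.

\section{Construction of a pulse}\label{sec:pulse}

We write $q=q_+-q_-$. In the next two lemmas, double integrals are over $(0,h)\times\Omega$.

\begin{lemma}\label{lem:pulse}
Under Assumption~\ref{ass}, there exist $\zeta\in\Z(0,h)$ with $\|\zeta\|_*\leq1/2$ and a number $P\geq e^{-CR}$ such that
\begin{align}
&\Big|\int_0^h\zeta(t,x)^je^{\mu t}\,\mathrm dt\Big|\leq e^{-c\Lambda}
\qquad\forall x\in\Omega,\ j\in\{1,m\},\ \mu\in[-2\nu\Lambda,2\nu\Lambda], \label{eq:Pa}\\
&\iint|q|\,\zeta^{m-1}\leq e^{D}P,\qquad \iint q_-\zeta^{m-1}\leq e^{-cR}P, \label{eq:Pb}\\
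&\iint q_+\zeta^{m-1}|w(x)|^2\geq e^{-CD}P\|w\|^2\qquad\forall w\in E_\Lambda^{\mathbb C}. \label{eq:Pc}
\end{align}
\end{lemma}

The pulse is exponentially small on $K$. What matters is that the bounds \eqref{eq:Pb} and \eqref{eq:Pc} differ only by a factor $e^{CD}$, with $D\ll R$.

\begin{proof}
Multiplication by $e^{(b+1)t}$ turns a trajectory with reaction coefficient $-1$ into one with coefficient $b$. We may therefore assume that $b=-1$, provided we prove \eqref{eq:Pa} for $|\mu|\leq3\nu\Lambda$. It is also enough to obtain $\|\zeta\|_*\leq e^{CR}$, since we can then rescale $\zeta$ and $P$. We work on $\tO$ and restrict to $\Omega$ at the end.

\medskip\noindent\emph{Step 1: the time profile.}
Set $\sigma=R^2$, $\sigma_0=\sigma/(10m)$ and $n=\lfloor\Lambda/(40m)\rfloor-1$. As in \cite[Section 1.3]{Hormander}, let $\chi$ be the convolution of $n+1$ copies of the uniform probability density on $[0,h/(2n+2)]$. It is a probability density supported in $[0,h/2]$. The derivative of each factor is a measure of total variation $4(n+1)/h\leq\sigma_0$. Hence
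\[
\|\chi^{(j)}\|_{L^1}\leq\sigma_0^j,\qquad\|\chi^{(j)}\|_{L^\infty}\leq\sigma_0^{j+1},\qquad0\leq j\leq n.
\]
Let $g(t)=\chi(t)\cos(\sigma t)$. For $\mathrm{Re}\,\lambda\geq0$ and $t\geq h/2$, integrating by parts $n$ times gives
\begin{equation}\label{eq:g}
\Big|\int g(s)e^{-\lambda(t-s)}\,\mathrm ds\Big|\leq e^{-(t-h/2)\mathrm{Re}\,\lambda}\max_\pm\Big(\frac{\sigma_0}{|\lambda\pm i\sigma|}\Big)^n.
\end{equation}
In particular, the Fourier transform $\hat g$ is bounded by $15^{-n}$ outside the band $\Sigma=\{\sigma'\in\R\mid\sigma/2\leq|\sigma'|\leq2\sigma\}$. Moreover $|\hat g(\sigma)|=|1+\hat\chi(2\sigma)|/2\geq1/4$.

\medskip\noindent\emph{Step 2: proof of \eqref{eq:Pa} for any space profile.}
Let $\beta\in L^\infty(\omega)$ be real, with $\|\beta\|_{L^\infty}\leq e^{CR}$. Let $G(s,x,x')$ be the Dirichlet kernel of $e^{s(\Delta-1)}$ on $\tO$, and set $k(s,x)=\int G(s,x,x')\beta(x')\,\mathrm dx'$. The response to the control $g(t)\beta(x)$ is
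\[
\zeta_\beta(t)=\int_0^\infty g(t-s)k(s)\,\mathrm ds=\mathrm{Re}\big(e^{i\sigma t}W(t)\big),\qquad
W(t)=\int_0^\infty\chi(t-s)e^{-i\sigma s}k(s)\,\mathrm ds .
\]
We have $\|\partial_t^jW\|_{L^\infty}\leq e^{CR}\sigma_0^j$ for $j\leq n$. Expand $\beta$ in the eigenfunctions of $\tO$ and apply \eqref{eq:g} to each mode. Since $\sigma_0/\sigma\leq1/30$ and the eigenfunctions are polynomially bounded, we obtain
\begin{equation}\label{eq:tail}
\|\zeta_\beta(t)\|_{L^\infty}\leq e^{-n}e^{-(t-h/2)}\qquad\forall t\geq h/2 .
\end{equation}
We define $\zeta=\zeta_\beta$ on $[0,h/2]$, and we steer it to zero on $[h/2,h]$ by \eqref{eq:NC}. Then $\zeta\in\Z(0,h)$, $\|\zeta\|_*\leq e^{CR}$, and $|\zeta|\leq e^{-n/2}$ on $[h/2,h]$.

Let $\chi_1(t)=\int_{t-h/2}^\infty\chi$. This function equals $1$ for $t\leq h/2$, vanishes for $t\geq h$, and satisfies $|\chi_1^{(j)}|\leq\sigma_0^j$. Up to an error $e^{-c\Lambda}$, the integral in \eqref{eq:Pa} equals $\int_\R\chi_1\zeta_\beta^je^{\mu t}\,\mathrm dt$, which is an average of terms
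\[
\int_\R e^{(\mu+i(j_1-j_2)\sigma)t}\,\chi_1W^{j_1}\overline W^{j_2}\,\mathrm dt,\qquad j_1+j_2=j .
\]
Since $j$ is odd, $j_1\neq j_2$. After $n$ integrations by parts, Leibniz's formula bounds each term by $e^{CR}((m+1)\sigma_0/\sigma)^n\leq e^{CR}5^{-n}$. This proves \eqref{eq:Pa}.

\medskip\noindent\emph{Step 3: a point source in free space.}
In Steps 3 and 4 we assume that the second alternative of item 1 in Assumption~\ref{ass} holds. Shrinking the ball towards $x_0$, we find $p\in U$ and $\varrho_0>0$ such that
\[
\overline B(p,\varrho_0)\cap K=\{x_0\},\qquad\overline B(p,3\varrho_0)\subset\tO .
\]
For $\varrho_0\leq\varrho\leq\mathrm{diam}\,\tO$, define
\[
v(t,\varrho)=\int_0^\infty g(t-s)\Gamma(s,\varrho)\,\mathrm ds,\qquad\Gamma(s,\varrho)=1_{s>0}\,(4\pi s)^{-d/2}e^{-s-\varrho^2/(4s)} .
\]
The time Fourier transform $\hat\Gamma(\sigma',\varrho)$ is the kernel of $(1+i\sigma'-\Delta)^{-1}$ on $\R^d$. By the asymptotics of modified Bessel functions, its modulus is comparable to $|\sigma'|^{(d-3)/4}\exp(-\varrho\sqrt{|\sigma'|/2})$ for large $|\sigma'|$, uniformly in $\varrho$.

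Set $S(\varrho)=\max_{\sigma'\in\Sigma}|\hat v(\sigma',\varrho)|$ and $S_0=S(\varrho_0)$. Since $\hat v=\hat g\,\hat\Gamma$ and $R/2\leq\sqrt{|\sigma'|/2}\leq R$ on $\Sigma$, we have
\begin{equation}\label{eq:S}
S_0\geq e^{-\varrho_0R},\qquad c\,e^{-R(\varrho-\varrho_0)}S_0\leq S(\varrho)\leq Ce^{-R(\varrho-\varrho_0)/2}S_0 .
\end{equation}
The frequencies outside $\Sigma$ contribute at most $C15^{-n}$ to $v$. Applying \eqref{eq:g} to the spatial Fourier modes, we also get $\int_{h/2}^\infty|v|\,\mathrm dt\leq e^{-n}$. Both quantities are negligible compared with $S(\varrho)$. Fourier inversion and the inequality $|\hat v|\leq\int|v|\,\mathrm dt$ then give
\begin{equation}\label{eq:v}
\sup_t|v(t,\varrho)|\leq CR^2S(\varrho),\qquad\int_0^{h/2}|v(t,\varrho)|\,\mathrm dt\geq\tfrac12S(\varrho).
\end{equation}

\medskip\noindent\emph{Step 4: moving the source into $\omega$.}
This is a quantitative Runge approximation by duality, in the spirit of \cite{RS}. Choose a path in $U$ from $\omega$ to $p$. For $x\in K$, the function $(s,x')\mapsto G(s,x,x')$, extended by zero for $s\leq0$, solves the homogeneous equation for $s\in\R$ and $x'$ near the path. It is bounded there uniformly in $x$, because $0\leq G\leq\Gamma$. By interior analyticity, the functions $G(s,x,\cdot)$ extend holomorphically to a fixed connected complex neighborhood $\mathcal U$ of the path, with a bound independent of $s$ and $x\in K$.

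Fix a ball $B\subset\omega\cap\mathcal U$. By \eqref{eq:AP} and Young's inequality,
\[
|\Phi(p)|\leq e^{CR}\|\Phi\|_{L^1(B)}+e^{-2\varrho_0R}\|\Phi\|_{L^\infty(\mathcal U)}
\]
for all bounded holomorphic $\Phi$. The Hahn--Banach theorem provides $\beta\in L^\infty(B)$ such that $\|\beta\|_{L^\infty}\leq e^{CR}$ and
\[
\Big|\Phi(p)-\int_B\beta\,\Phi\Big|\leq e^{-2\varrho_0R}\|\Phi\|_{L^\infty(\mathcal U)} .
\]
As $G$ is real, we may replace $\beta$ by its real part when $\Phi=G(s,x,\cdot)$. We use this profile in Step 2. Then, on $K$, the function $\zeta_\beta$ differs by at most $Ce^{-\varrho_0R}S_0$ from
\[
v_p(t,x)=\int_0^\infty g(t-s)G(s,x,p)\,\mathrm ds .
\]
The difference $v(t,|x-p|)-v_p(t,x)$ solves the homogeneous equation in $\tO$, with zero initial datum and boundary values $v$. By the maximum principle, \eqref{eq:S} and \eqref{eq:v}, it is bounded by $CR^2e^{-\varrho_0R}S_0$. Therefore
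\[
|\zeta(t,x)-v(t,|x-p|)|\leq e^{-cR}S_0\qquad\forall t\in[0,h/2],\ \forall x\in K .
\]
We have $|x-p|\geq\varrho_0$ on $K$ and $|x-p|\geq\varrho_0+c$ on $K\setminus\mathcal V$. Setting $\delta=D/R$, we conclude that
\begin{subequations}\label{eq:zeta}
\begin{align}
&|\zeta|\leq CR^2S_0\ \text{ on }K,\qquad|\zeta|\leq e^{-cR}S_0\ \text{ on }K\setminus\mathcal V,\\
&\int_0^h|\zeta|\,\mathrm dt\geq c\,e^{-D}S_0\ \text{ on }K\cap B(x_0,\delta).
\end{align}
\end{subequations}

\medskip\noindent\emph{Step 5: conclusion.}
If $x_0\in\omega$, we take instead $\zeta=g(t)\beta(x)$, where $\beta\in C_c^\infty(\omega\cap\mathcal V)$ equals $1$ near $x_0$. This is a trajectory with $\|\zeta\|_*\leq R^C$. It satisfies \eqref{eq:zeta} with $S_0=1$, and Step 2 with $W=\chi\beta$ gives \eqref{eq:Pa}.

In both cases we set $P=S_0^{m-1}$, so that \eqref{eq:Pb} follows from \eqref{eq:zeta}. On the ball of radius $\delta^N$ given by Assumption~\ref{ass}, H\"older's inequality yields
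\[
q\int_0^h\zeta^{m-1}\,\mathrm dt\geq\exp(-\delta^{-N}-CD)\,P .
\]
Lemma~\ref{lem:ball} and \eqref{eq:scales3} now give \eqref{eq:Pc}.
\end{proof}

\section{Spectral reduction and control of the low modes}\label{sec:modes}

Set $\mu_j=\nu\lambda_j-a$. With $\varphi_0\in E_\Lambda$ we associate the adjoint state
\[
\varphi(t)=\sum_{\lambda_j\leq\Lambda}e^{\mu_jt}\langle\varphi_0,e_j\rangle e_j .
\]
It is an entire function of $t$, and its exponents satisfy $|\mu_j|\leq2\nu\Lambda$. Along the solutions of \eqref{eq:y},
\begin{equation}\label{eq:dual}
\frac{\mathrm d}{\mathrm dt}\langle y,\varphi\rangle=\int_\Omega q\,f(z)\,\varphi\,\mathrm dx .
\end{equation}

\subsection{Observation by a train of pulses}

We place pulses at the times $s_l=3lh$, for the integers $l$ such that $1\leq l\leq\tau/(3h)$. The next lemma says that every adjoint state is detected by one of them.

\begin{lemma}\label{lem:obs}
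For every $\varphi_0\in E_\Lambda$ with $\|\varphi_0\|=1$, there exist an index $l$ and $\xi\in\Z(-h,2h)$ such that $\|\xi\|_*\leq1$ and
\[
\Big|\iint q\,\zeta(t)^{m-1}\xi(t)\,\varphi(s_l+t)\Big|\geq e^{-CR},
\]
with $C$ independent of $\varphi_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: removing the exponential growth.}
The function $H(s)=\log\|\varphi(s)\|$ is convex on $\R$, and $|H'|\leq2\nu\Lambda$. The interval $[0,\tau]$ contains at least $\tau/(32r)$ nonoverlapping intervals of length $16r$. On one of them, say $[s_0-8r,s_0+8r]$, the derivative $H'$ varies by at most $C\Lambda r/\tau$. Let
\[
\mu=H'(s_0),\qquad\Psi(s)=e^{-\mu(s-s_0)}\varphi(s)/\|\varphi(s_0)\| .
\]
Since $\|\Psi(s)\|=\|\Psi(\mathrm{Re}\,s)\|$ and $\Lambda r^2/\tau=D$, we obtain
\begin{equation}\label{eq:Psi}
e^{-CD}\leq\|\Psi(s)\|\leq e^{CD}\qquad\text{for }s\in\mathbb C,\ |s-s_0|\leq8r .
\end{equation}

\medskip\noindent\emph{Step 2: a complex time at which $\Psi$ varies slowly.}
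Set $\vartheta=\mu+b-(\mu+a)/\nu$, so that $|\vartheta|h\leq D$. Consider the measure $\mathrm d\pi=q_+\zeta^{m-1}e^{\vartheta t}\,\mathrm dt\,\mathrm dx$ on $(0,h)\times\Omega$, and denote the norm of $L^2(\pi)$ by $|\cdot|_\pi$. For fixed $s$, we view $\Psi(s)$ as a function of $(t,x)$ that does not depend on $t$. By \eqref{eq:Pb}, \eqref{eq:Pc} and \eqref{eq:Psi},
\begin{equation}\label{eq:range}
\max_{|s-s_0|\leq r/2}|\Psi(s)|_\pi^2\geq e^{-CD}P,\qquad\max_{|s-s_0|\leq8r}|\Psi(s)|_\pi^2\leq e^{CD}P .
\end{equation}
Let $\varkappa=C_1D/r$, and let $s_*$ maximize $e^{-\varkappa|s-s_0|}|\Psi(s)|_\pi$ over the disc $|s-s_0|\leq2r$. If the constant $C_1$ is large enough, \eqref{eq:range} implies that
\[
|s_*-s_0|\leq r,\qquad|\Psi(s_*)|_\pi^2\geq e^{-CD}P .
\]
By maximality, $|\Psi(s)|_\pi\leq e\,|\Psi(s_*)|_\pi$ on the circle $|s-s_*|=1/\varkappa$. Cauchy's inequalities give $|\Psi^{(j)}(s_*)|_\pi\leq e\,j!\,\varkappa^j|\Psi(s_*)|_\pi$. Moreover $\varkappa h=C_1R^{-\alpha}$. Summing the Taylor series, we find for $\iota\in\{1,-1/\nu\}$ that
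\begin{equation}\label{eq:slow}
\Big(\iint|\Psi(s_*+\iota t,x)-\Psi(s_*,x)|^2\,\mathrm d\pi\Big)^{1/2}\leq CR^{-\alpha}|\Psi(s_*)|_\pi .
\end{equation}

We introduce the entire function
\[
I(s)=\iint q\,\zeta^{m-1}e^{\vartheta t}\,\Psi(s+t)\,\overline{\Psi(s_*-t/\nu)} .
\]
By \eqref{eq:slow}, the contribution of $q_+$ to $I(s_*)$ is $(1+\mathrm o(1))|\Psi(s_*)|_\pi^2$. By \eqref{eq:Pb} and \eqref{eq:Psi}, that of $q_-$ is at most $e^{CD-cR}P$ in modulus. The same two estimates bound $I$ from above. Hence
\begin{equation}\label{eq:I}
|I(s_*)|\geq e^{-CD}P,\qquad|I(s)|\leq e^{CD}P\quad\text{for }|s-s_0|\leq7r .
\end{equation}

\medskip\noindent\emph{Step 3: from $s_*$ to a pulse time.}
The interval $[s_0-r,s_0+r]$ contains $J\geq r/(2h)$ consecutive pulse times. Let $Q$ be the Lagrange interpolation polynomial of $I$ at these points. Hermite's remainder formula on the circle $|s-s_0|=7r$ gives
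\[
|I(s_*)-Q(s_*)|\leq\tfrac76\,3^{-J}e^{CD}P\leq\tfrac12|I(s_*)| ,
\]
where we used \eqref{eq:I} and $D\ll r/h$. The moduli at $s_*$ of the Lagrange basis polynomials have a sum at most
\[
\sum_{i=1}^J\frac{(2r)^{J-1}}{(3h)^{J-1}(i-1)!\,(J-i)!}=\frac{(4r/(3h))^{J-1}}{(J-1)!}\leq e^{2r/h}\leq e^R .
\]
Therefore $|I(s_l)|\geq e^{-CR}$ for some $l$.

\medskip\noindent\emph{Step 4: the trajectory $\xi$.}
Expanding in eigenfunctions, we see that
\[
\xi_0(t):=e^{t(\Delta+b)}\overline{\Psi(s_*)}=e^{(\vartheta-\mu)t}\,\overline{\Psi(s_*-t/\nu)} .
\]
This is an uncontrolled complex solution of the first equation, bounded by $e^{CD}$ on $[-h,h]\times\Omega$. It satisfies
\[
\iint q\,\zeta^{m-1}\xi_0(t)\,\varphi(s_l+t)=\|\varphi(s_0)\|\,e^{\mu(s_l-s_0)}I(s_l).
\]
Since $\Lambda\tau=R$, the right-hand side has modulus at least $e^{-CR}$. Such a bound persists when $\xi_0$ is replaced by its real part or by its imaginary part, and we make the appropriate replacement.

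On $[-h,0]$, we subtract from $\xi_0$ the trajectory \eqref{eq:NC} that goes from $\xi_0(-h)$ to zero. On $[h,2h]$, we steer $\xi_0(h)$ to zero by \eqref{eq:NC}. The result belongs to $\Z(-h,2h)$, equals $\xi_0$ on $[0,h]$, and has norm at most $e^{C/h+CD}\leq e^R$. Dividing it by $e^R$ gives $\xi$.
\end{proof}

\subsection{Exact control of the low modes}

We state the next lemma for a normalized nonlinearity, so that it can be used at both small and large amplitudes.

\begin{lemma}\label{lem:stage}
For every $\eta\in(0,1/6)$ there exists $M>0$ such that the following holds for all large $R$. Let $F\in C([-1,1])$, $\kappa\in\R$ and $y_0\in L^2(\Omega)$ satisfy
\[
\sup_{|s|\leq1}|F(s)-\kappa s-s^m|\leq e^{-L},\qquad|\kappa|\leq e^{2mL},\qquad\|y_0\|\leq e^{-6\eta L}.
\]
Then there exists $z\in\Z(0,M\tau)$ with $\|z\|_*\leq1$ such that the solution of \eqref{eq:y}, with $F$ in place of $f$ and $y(0)=y_0$, satisfies $\Pi_\Lambda y(M\tau)=0$.
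\end{lemma}

\begin{proof}
Fix $M>5$ such that $\frac4\pi\arctan\sqrt{2/(M-3)}\leq\eta/(8m)$. For a bounded function $\phi$ on $(0,M\tau)\times\Omega$, define $\mathcal M\phi\in E_\Lambda$ by
\[
\langle\mathcal M\phi,\varphi_0\rangle=\int_0^{M\tau}\!\!\int_\Omega q\,\phi\,\varphi\qquad\forall\varphi_0\in E_\Lambda .
\]
Then $\|\mathcal M\phi\|\leq e^{CR}\|\phi\|_{L^\infty}$. In view of \eqref{eq:dual}, we must solve $\mathcal MF(z)=-\Pi_\Lambda y_0$.

The reference trajectory is $\bar z=\sum_l\zeta(\cdot-s_l)$. The pulses have disjoint supports. Hence $\|\bar z\|_*\leq1/2$, and \eqref{eq:Pa} gives
\begin{equation}\label{eq:ref}
\|\mathcal M(\kappa\bar z+\bar z^m)\|\leq(1+|\kappa|)e^{CR-c\Lambda}\leq e^{-L}.
\end{equation}
The linearized map is $\mathcal L\xi=\mathcal M\big((\kappa+m\bar z^{m-1})\xi\big)$, defined on $\Z(0,M\tau)$.

\medskip\noindent\emph{Step 1: the linearized map is onto.}
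We claim that every unit vector $\varphi_0\in E_\Lambda$ satisfies
\begin{equation}\label{eq:onto}
\sup_{\|\xi\|_*\leq1}|\langle\mathcal L\xi,\varphi_0\rangle|\geq e^{-\eta L}.
\end{equation}
Assume the contrary. Take $l$ and $\xi$ from Lemma~\ref{lem:obs}, and consider the entire function
\[
\ell(s)=\kappa\int_{-h}^{2h}\!\int_\Omega q\,\xi(t)\,\varphi(s+t).
\]
If $s\in[2\tau,(M-1)\tau]$, the support of $\xi(\cdot-s)$ meets no pulse. Thus $\ell(s)=\langle\mathcal L\xi(\cdot-s),\varphi_0\rangle$, and $|\ell|\leq e^{-\eta L}$ on this segment. The segment is a radius of the disc $|s-2\tau|\leq(M-3)\tau$, on which $|\ell|\leq|\kappa|e^{CR}\leq e^{3mL}$.

In the unit disc slit along $[0,1]$, the harmonic measure of the circle at a point $-x<0$ is $\frac4\pi\arctan\sqrt x$. By our choice of $M$, the two-constants theorem gives
\[
\log|\ell(s_l)|\leq-\eta L+\frac{\eta}{8m}(3m+\eta)L\leq-\frac{\eta L}2 .
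\]
The support of $\xi(\cdot-s_l)$ meets only the pulse of index $l$. Lemma~\ref{lem:obs} therefore yields
\[
e^{-CR}\leq|\langle\mathcal L\xi(\cdot-s_l),\varphi_0\rangle-\ell(s_l)|\leq2e^{-\eta L/2}.
\]
This contradicts $R\ll L$ and proves \eqref{eq:onto}.

By \eqref{eq:onto} and convex separation in finite dimension, the image of the unit ball under $\mathcal L$ contains the open ball of $E_\Lambda$ of radius $e^{-\eta L}$. Choosing preimages of the basis vectors, we obtain a linear right inverse $\mathcal R$ of $\mathcal L$ whose norm is at most $2(\dim E_\Lambda)^{1/2}e^{\eta L}\leq e^{2\eta L}$.

\medskip\noindent\emph{Step 2: the nonlinear equation.}
Let $\mathcal B$ be the closed ball of $E_\Lambda$ of radius $e^{-5\eta L}$. For $w\in\mathcal B$ we have $\|\mathcal Rw\|_*\leq e^{-3\eta L}\leq1/2$. The map
\[
\mathcal E(w)=\mathcal MF(\bar z+\mathcal Rw)-w
\]
is continuous on $\mathcal B$. Expanding $(\bar z+\mathcal Rw)^m$ and using \eqref{eq:ref}, we find
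\[
\|\mathcal E(w)\|\leq e^{-L}+e^{CR}\big(e^{-6\eta L}+e^{-L}\big)\leq\tfrac12e^{-5\eta L}.
\]
Hence $w\mapsto-\Pi_\Lambda y_0-\mathcal E(w)$ maps $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $w$, and $z=\bar z+\mathcal Rw$ has the required properties.
\end{proof}

\section{Null controllability}\label{sec:null}

The results of this section hold for both the distributed control \eqref{eq:z} and the boundary control \eqref{eq:zb}. They concern continuous functions $f$ such that
\begin{equation}\label{eq:f}
f(s)=f_1s+f_ms^m+\mathrm O(|s|^{m+1})\quad\text{as }s\to0,\qquad f_1\in\R,\quad f_m\neq0 .
\end{equation}

\subsection{Local result}

\begin{theorem}\label{thm:local}
Let $\nu>0$ and $a,b\in\R$. Suppose that Assumption~\ref{ass} holds and that $f$ satisfies \eqref{eq:f} with $m\geq3$ odd. For all $T>0$ and $\theta\in(0,1/m)$, there exist $\rho_0,C>0$ with the following property. Whenever $\|y_0\|+\|z_0\|_{L^\infty}\leq\rho_0$, there is a control such that $y(T)=z(T)=0$ and
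\[
\|u\|_{L^\infty}\leq C\big(\|y_0\|+\|z_0\|_{L^\infty}\big)^\theta .
\]
\end{theorem}

\begin{proof}
We may assume that $T\leq1$. On $[0,T/2]$ we steer $z$ to zero by \eqref{eq:NC}. For small data this gives $\|y(T/2)\|\leq C(\|y_0\|+\|z_0\|_{L^\infty})$, and we may assume that $y(T/2)\neq0$.

Choose $\eta\in(0,1/6)$ such that $1/(m+3\eta)\geq\theta$, and set
\[
\varepsilon(R)=e^{-2L},\qquad\rho(R)=|f_m|\,e^{-(2m+6\eta)L}.
\]
We describe one cycle, which starts from a state with $z=0$ and $\|y\|\leq\rho(R)$. The rescaled unknowns $y/(f_m\varepsilon^m)$ and $z/\varepsilon$ solve the cascade with nonlinearity
\[
F(s)=\frac{f(\varepsilon s)}{f_m\varepsilon^m}=\frac{f_1}{f_m}\varepsilon^{1-m}s+s^m+\mathrm O(\varepsilon),\qquad|s|\leq1 .
\]
For large $R$, Lemma~\ref{lem:stage} applies. It provides a trajectory with $\|z\|_*\leq\varepsilon$ such that $z=0$ and $\Pi_\Lambda y=0$ after time $M\tau$. We then apply no control during a time $R^{-\alpha/4}$. Throughout the cycle we have $\|y\|\leq C\varepsilon$. At its end, dissipation gives
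\[
\|y\|\leq C\exp\big(-\nu\Lambda R^{-\alpha/4}\big)=C\exp\big(-\nu R^{1+3\alpha/4}\big)\leq\rho(2R).
\]

Define $R_0$ by $\rho(R_0)=\|y(T/2)\|$, and run the cycles with $R=2^jR_0$ for $j=0,1,2,\dots$ Their total duration is at most $CR_0^{-\alpha/4}$. If $\rho_0$ is small, then $R_0$ is as large as needed, and this duration is less than $T/2$. The state tends to zero along the cycles, so it vanishes at their final time, after which we set $u=0$. During the cycles,
\[
\|u\|_{L^\infty}\leq\varepsilon(R_0)=\big(\|y(T/2)\|/|f_m|\big)^{1/(m+3\eta)} .\qedhere
\]
\end{proof}

\begin{remark}
Applying this control to the state sampled at the multiples of $T$ defines a sampled-data feedback for which the origin is stable and is reached in finite time from small data. This remains true when the linearized cascade is not stabilizable. We do not claim that the feedback is continuous away from the origin.
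\end{remark}

\subsection{Global result}

\begin{theorem}\label{thm:global}
In addition to the assumptions of Theorem~\ref{thm:local}, suppose that $f(s)=f_\infty s^{m'}+\mathrm O(|s|^{m'-1})$ as $|s|\to\infty$, with $f_\infty\neq0$ and $m'\geq3$ odd. Then, for every $T>0$ and every $(y_0,z_0)\in L^2(\Omega)\times L^\infty(\Omega)$, there is a bounded control such that $y(T)=z(T)=0$.
\end{theorem}

\begin{proof}
We may assume that $T\leq1$. We steer $z$ to zero on $[0,T/4]$. We then use Lemma~\ref{lem:stage} with $m'$ in place of $m$, with $\kappa=0$ and $\eta=1/7$, and at the large amplitude $\varepsilon=e^{2L}$. The function $F(s)=f(\varepsilon s)/(f_\infty\varepsilon^{m'})$ satisfies $|F(s)-s^{m'}|\leq C/\varepsilon$ on $[-1,1]$, and the rescaled datum $y(T/4)/(f_\infty\varepsilon^{m'})$ is admissible for large $R$. We thus reach $z=0$ and $\Pi_\Lambda y=0$ at time $T/4+M\tau\leq3T/8$. With no further control,
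\[
\|y(T/2)\|\leq C\big(\|y(T/4)\|+e^{2m'L}\big)e^{-\nu\Lambda T/8}.
\]
The right-hand side tends to zero as $R\to\infty$, because $L\ll\Lambda$. It remains to apply Theorem~\ref{thm:local} on $[T/2,T]$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:global} covers the cubic coupling of \cite{CGR}, localized away from $\omega$. It also covers $f(z)=z+\varepsilon z^3$ for every $\varepsilon\neq0$. An arbitrarily small cubic term therefore removes any resonance or minimal time of a linear cascade that satisfies Assumption~\ref{ass}.
\end{remark}

\subsection{Optimality}

\begin{theorem}\label{thm:sharp}
Let $\Omega=B(0,2)$, $O=B(0,1)$, $q=1_O$, $\nu=1$ and $a=\lambda_1$. Let the control act on $\omega\subset\Omega\setminus\overline O$ or on the boundary. There exists $b>0$ such that, for every $T>0$ and $\rho>0$:
\begin{enumerate}
\item if $f$ is linear, the state $(\rho e_1,0)$ cannot be steered to zero;
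\item if \eqref{eq:f} holds with $m\geq2$ even, any control that steers $(\rho f_me_1,0)$ to zero in time $T$ satisfies $\|u\|_{L^\infty}\geq c$;
\item if \eqref{eq:f} holds with $m\geq3$ odd, any control that steers $(\rho e_1,0)$ to zero in time $T$ satisfies $\|u\|_{L^\infty}\geq c\min(1,\rho^{1/m})$.
\end{enumerate}
Here $e_1>0$ is the first eigenfunction, and $c>0$ does not depend on $\rho$.
\end{theorem}

\begin{proof}
The Fourier transform of $1_Oe_1$ is real and radial, and it is positive at the origin. If it were nonnegative, it would be integrable because $1_Oe_1$ is bounded, and $1_Oe_1$ would be continuous. It therefore vanishes on a sphere, whose radius we call $\sqrt b$.

This Fourier transform is an entire function of $k\cdot k$, $k\in\mathbb C^d$, so its quotient by $k\cdot k-b$ is entire. By \cite[Theorem 7.3.2]{Hormander}, there is a function $\psi\in H^2(\R^d)$ supported in $\overline O$ such that $\Delta\psi+b\psi=-1_Oe_1$. The quantity $V=\langle y,e_1\rangle+f_1\langle z,\psi\rangle$, where $f_1=f'(0)$, then satisfies
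\[
\dot V=\int_Oe_1\big(f(z)-f_1z\big)\,\mathrm dx .
\]
Since $z_0=0$, we have $\|z\|_{L^\infty}\leq C\|u\|_{L^\infty}$. In the first case, $V$ is constant. In the second case, $f_mV(0)>0$ and $f_mV$ is nondecreasing when $u$ is small. In the third case, $|\dot V|\leq C\|u\|_{L^\infty}^m$ when $u$ is small. The three claims follow.
\end{proof}

\begin{remark}
Let $f$ be real analytic with $f(0)=0$. By Theorems~\ref{thm:local} and~\ref{thm:sharp}, the cascade is locally null controllable with small controls, for all the regions of Example~\ref{ex} and all coefficients, if and only if $f$ is nonlinear and its first nonlinear term has odd degree.
\end{remark}

\section{Boundary coupling}\label{sec:bc}

We now return to \eqref{eq:LPT} and to its multidimensional counterpart
\begin{subequations}\label{eq:bc}
\begin{align}
&\partial_ty=\nu\Delta y+ay, &&\nu\,\partial_{\mathbf n}y=q\,f(z)\ \text{ on }\partial\Omega,\\
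&\partial_tz=\Delta z+bz, &&\partial_{\mathbf n}z=1_\gamma u\ \text{ on }\partial\Omega,
\end{align}
\end{subequations}
where $\mathbf n$ is the outward normal. We consider the collocated case, which is the one where modes are lost in \cite{LPT}. More precisely, $q\in L^\infty(\partial\Omega)$ is nonnegative, and it is bounded below by a positive constant on a nonempty open set $\gamma_0\subset\gamma$.

\begin{theorem}\label{thm:bc}
Under the same assumptions on $f$, the conclusions of Theorems~\ref{thm:local} and~\ref{thm:global} hold for \eqref{eq:bc} and for \eqref{eq:LPT}, for all values of the coefficients.
\end{theorem}

\begin{proof}
We begin with \eqref{eq:bc}. We take $\alpha=1/25$, use the Neumann eigenfunctions, and read every integral against $q$ as an integral over $\partial\Omega$. Then \eqref{eq:dual} remains true, as does the bound $\|y(t)\|\leq C(\|y_0\|+\|f(z)\|_{L^\infty})$ for $t\leq1$. The proofs of Lemmas~\ref{lem:obs} and~\ref{lem:stage} and of the two theorems carry over once we have \eqref{eq:NC}, a pulse satisfying \eqref{eq:Pa} and \eqref{eq:Pb}, and the lower bound in \eqref{eq:range}. Indeed, that lower bound is the only place where \eqref{eq:Pc} is used.

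\medskip\noindent\emph{Estimate \eqref{eq:NC}.}
Let $\tO$ be the extension of $\Omega$ across $\gamma$. The Neumann heat equation on $\tO$ is null controllable in time $T/2$, at cost $e^{C/T}$, by $L^2$ controls supported in a closed ball of $\tO\setminus\overline\Omega$ \cite{FCGBGP}. Let $z$ evolve freely in $\Omega$ until a time $t_0\in(0,T/2)$. Extend $z(t_0)$ by zero, apply this control, and restrict the solution to $\Omega$. By the standard bounds on the Neumann heat kernel and its gradient, the trajectory is bounded by $e^{C/T}\|z_0\|_{L^\infty}$, and its Neumann control is bounded by $e^{C/T}(t-t_0)^{-1/2}\|z_0\|_{L^\infty}$ for $t>t_0$. Averaging over $t_0$ yields a bounded control and proves \eqref{eq:NC}.

\medskip\noindent\emph{The pulse.}
Take $b=-1$ and $u=g(t)\beta(x)$, where $\beta\in C_c^\infty(\gamma_0)$ equals $1$ on a nonempty open set $\gamma_1$. Step 2 of the proof of Lemma~\ref{lem:pulse} applies with $k(s,x)=\int_{\partial\Omega}G(s,x,\cdot)\beta$, where $G$ is now the Neumann kernel on $\Omega$, because $\int_0^\infty\|k(s)\|_{L^\infty}\,\mathrm ds<\infty$. It gives \eqref{eq:Pa}, \eqref{eq:tail} and $\|\zeta\|_*\leq R^C$.

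We have $\hat\zeta_\beta(\sigma)=\hat g(\sigma)Z$, where $(\lambda^2-\Delta)Z=0$, $\partial_{\mathbf n}Z=\beta$ and $\lambda=\sqrt{1+i\sigma}$. Extend $\beta$ to a smooth function supported near $\partial\Omega$ with zero normal derivative, and set
\[
Z_0=\lambda^{-1}\beta\exp\big(-\lambda\,\mathrm{dist}(\cdot,\partial\Omega)\big).
\]
Then $\partial_{\mathbf n}Z_0=\beta$, and $(\lambda^2-\Delta)Z_0$ is bounded uniformly in $R$. The Neumann Laplacian generates an analytic semigroup on $C(\overline\Omega)$ \cite{Stewart}, so that $\|Z-Z_0\|_{L^\infty}\leq CR^{-2}$. Together with \eqref{eq:tail}, this gives $\int_0^h|\zeta|\,\mathrm dt\geq c/R$ on $\gamma_1$. After normalization, \eqref{eq:Pb} holds with $P=1$, and $q\int_0^h\zeta^{m-1}\,\mathrm dt\geq R^{-C}$ on $\gamma_1$.

\medskip\noindent\emph{The lower bound.}
By duality, \eqref{eq:NC} with control region $\gamma_1$ and time $\Lambda^{-1/2}$ implies that
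\begin{equation}\label{eq:bobs}
\|w\|\leq e^{C\sqrt\Lambda}\max_{0\leq t\leq\Lambda^{-1/2}}\|e^{t\Delta}w\|_{L^2(\gamma_1)}\qquad\forall w\in E_\Lambda^{\mathbb C}.
\end{equation}
For such $t$, the function $e^{t\Delta}\Psi(s_0)$ equals $\Psi(s_0-t/\nu)$ up to a factor $e^{\mathrm O(\sqrt\Lambda)}$, and $t/\nu\leq r/2$. The lower bound in \eqref{eq:range} follows.

\medskip\noindent\emph{System \eqref{eq:LPT}.}
After changing the sign of $y$, the coupling measure is the Dirac mass at $0$. The $e_j$ are now the eigenfunctions with $e_j'(0)=e_j(1)=0$. Their odd reflections about $x=1$ are Neumann eigenfunctions on $(0,2)$, so \eqref{eq:bobs} still holds. The equation for $z$, and hence the pulse, are those of \eqref{eq:bc}.

Only the choice of $\xi_0$ in Lemma~\ref{lem:obs} must be modified, since $y$ and $z$ have different boundary conditions. We take $\vartheta=\mu+b$ and replace $\Psi(s_*-t/\nu)$ by $\Psi(s_*)$ in the definition of $I$. We then use the uncontrolled solution $\xi_0(t,x)=e^{bt}\,\overline{\Psi(s_*,0)}$, which is constant in $x$. The estimates are unchanged.
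\end{proof}

\section{Conclusion}\label{sec:conclusion}

A nonlinear coupling of odd order makes a heat-heat cascade null controllable in any time and any dimension, wherever the control and coupling regions are placed and whatever the coefficients. The pulses replace the autonomous linearization, whose controllability depends on its spectrum, by a time-dependent one for which a positivity argument is available. Several questions are not addressed here: the linear cascade with equal operators in an arbitrary geometry, couplings $q$ that violate Assumption~\ref{ass}, cascades of three or more equations with pairwise disjoint regions, and output-feedback versions of the construction.

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:ball}}\label{app}

Let $w=\sum w_je_j\in E_\Lambda^{\mathbb C}$ with $\|w\|=1$. The function $\sum w_j\cosh(s\sqrt{\lambda_j})e_j(x)$ is harmonic in $\R\times\Omega$, and it is bounded by $H_0=e^{C\sqrt\Lambda}$ for $|s|\leq\mathrm{diam}\,\Omega$. Hence, if $B(x,4\varrho)\subset\Omega$, the function $w(x+\varrho\,\cdot)$ extends holomorphically to a fixed complex neighborhood of $\overline B(0,2)$, where it is bounded by $CH_0$. Denote by $\mathfrak m(B')$ the mean of $|w|/H_0$ over a ball $B'$. By \eqref{eq:AP},
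\[
\mathfrak m(B')\leq C\,\mathfrak m(B(x,\varrho))^{\theta_0}\qquad\text{for every ball }B'\subset B(x,2\varrho),
\]
with $C$ and $\theta_0$ independent of $x$ and $\varrho$.

Let $B_0$ be the ball concentric with $B$ of radius $\delta/4$. Since $\Omega$ is smooth and connected, there is a chain of balls $B_0,\dots,B_J$ such that $B_{i+1}\subset2B_i$ and $4B_i\subset\Omega$, the last ball is independent of $B$, and $J\leq C(1+\log(1/\delta))$. Iterating the previous inequality gives $\mathfrak m(B_J)\leq C\,\mathfrak m(B_0)^{\theta_0^J}$.

The spectral inequality of \cite{LR,LZ} states that $\|w\|_{L^2(B_J)}\geq e^{-C\sqrt\Lambda}$. Since $|w|\leq H_0$, it implies $\mathfrak m(B_J)\geq e^{-C\sqrt\Lambda}$ with a larger constant. Therefore $\mathfrak m(B_0)\geq\exp(-C\sqrt\Lambda\,\theta_0^{-J})$. As $\theta_0^{-J}\leq C\delta^{-A}$ for some $A\geq1$, the lemma follows from the Cauchy--Schwarz inequality. \qed

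\end{document}
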